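\documentclass[a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\title{Spectral expansions of overconvergent automorphic forms\\ on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\begin{document}
\maketitle

\begin{abstract}
Gouv\^ea and Mazur conjectured that sufficiently overconvergent modular forms of a fixed weight are spanned by those of finite slope. We prove a version of this in every dimension. Take a definite unitary group in $n$ variables and a split prime $p > 12n^2$, and consider its overconvergent automorphic forms for the parabolic of type $(1,n-1)$, which are analytic on polydiscs in $\mathbb{P}^{n-1}$. In every integer weight, we show that the finite slope generalised eigenforms span a dense subspace. On an explicit range of polydiscs, the spectral expansion of every form converges to it in the supremum norm once its terms are suitably grouped.

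We also count exactly the slopes below each of an infinite sequence of bounds. It follows that in every integer weight the number of slopes up to $s$ has order of magnitude $s^{n-1}$.
\end{abstract}

\section{Background}

The operator $U$ on a Banach space of overconvergent forms is compact, so Serre's theory \cite{Se} attaches to each form a formal expansion in generalised eigenforms of finite slope. Compactness does not imply that this expansion converges, or even that it determines the form. The question was raised for modular curves by Gouv\^ea and Mazur \cite{GM}; see also \cite[\S 3.8]{Ca}. Loeffler \cite{L1} proved convergence for $p=2$, tame level 1 and weight 0, in a range of radii, using the explicit triangular factorisation of $U$ found by Buzzard and Calegari \cite{BC}. Recently Wang \cite{W} has treated modular curves for $p \ge 5$. He obtains density of the finite slope forms, and convergence along a sequence of slope bounds after applying a sufficiently high power of $U$, by comparing the Newton polygon of $U$ with a lower bound for it.

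Overconvergent forms are defined equally well for groups compact at infinity, by Chenevier \cite{Ch} for Borel subgroups of $\GL_n$ and by Loeffler \cite{L2} for general parabolics. We know of no earlier result on the spanning question for $\GL_n$ with $n \ge 3$. Here the eigenvalues are expected to become ever more crowded, with about $s^{n-2}$ of them in a unit interval of slopes near $s$ even for the smallest flag variety $\mathbb{P}^{n-1}$. We shall settle the question for $\mathbb{P}^{n-1}$, for all $n$ and all integer weights, when $p > 12n^2$. The precise statements are Theorem \ref{main} and Corollaries \ref{density} and \ref{count}.

In place of the complete factorisation used in \cite{L1}, we cut each power series in two at a well-chosen degree $N$, and show that if the lower part dominates then it still dominates after applying $U$. This is the invariant cone argument of hyperbolic dynamics. It rests on two facts. Each of $n-1$ elementary factors of $U$ costs at most one power of $p$, however large $N$ is (\S\ref{det}). After fixing the residual Galois representation, no leading term has degree close to $N$, and this gap repays the cost (\S\ref{setup}).

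\section{A family of polydiscs}
\label{setup}

Let $n = d+1 \ge 2$. Let $E$ be a CM field with totally real subfield $E^+ \ne \mathbb{Q}$, and let $G$ be a unitary group over $E^+$ which becomes $\GL_n$ over $E$ and is compact at all infinite places. Let $p$ be an odd prime which splits completely in $E$. We fix a place $\mathfrak{p} \mid p$ of $E^+$ and identify $G(E^+_\mathfrak{p})$ with $\GL_n(\Qp)$, numbering rows and columns from 0 to $d$. Let $I \subset \GL_n(\Zp)$ be the group of matrices which are upper triangular mod $p$. We fix a level $K^\mathfrak{p}$ away from $\mathfrak{p}$, small enough that $I$ acts freely on
\[ Y = G(E^+) \backslash G(\mathbb{A}_{E^+}^\infty)/K^\mathfrak{p} = \xi_1 I \sqcup \dots \sqcup \xi_h I. \]

Let $L/\Qp$ be finite, with valuation $v(p)=1$ and residue field $\mathbb{F}$. Let $\Pi$ be the space of continuous functions $Y \to L$, with $v(\pi) = \min_{\xi} v(\pi(\xi))$. The group $\GL_n(\Qp)$ acts on it isometrically by right translation. The spherical Hecke operators at the good split places away from $p$ decompose $\Pi$ into a finite orthogonal sum of subrepresentations $\Pi_\m$, indexed by the mod $p$ systems of eigenvalues $\m$; we take $L$ large enough that these are all $\mathbb{F}$-valued. A bar will denote the reduction of the unit ball.

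Fix a weight $k \in \mathbb{Z}$. We shall work with series in $z = (z_0, \dots, z_d)$ of the form
\[ F(z) = \sum_{\mu \in \mathbb{Z}_{\ge 0}^d} F_\mu\, z_0^{k-|\mu|} z_1^{\mu_1} \cdots z_d^{\mu_d}, \qquad F_\mu \in \Pi, \quad |\mu| = \mu_1 + \dots + \mu_d. \]
For $x \in \mathbb{R}^d$ put $v_x(F) = \inf_\mu \left(v(F_\mu) + \mu \cdot x\right)$. We say that $F$ \emph{converges at $x$} if the terms of this infimum tend to infinity. Then $F$ is a $\Pi$-valued section of $\mathcal{O}(k)$ on the polydisc $\Omega_x = \{v(z_i/z_0) \ge x_i\} \subset \mathbb{P}^d$, and we call $\mu$ a \emph{leading exponent} if it attains the infimum. Matrices act by $(\gamma F)(z) = \gamma(F(\gamma^{-1}z))$. We write $\one = (1, \dots, 1)$.

Call $r \in \mathbb{R}^d$ \emph{admissible} if $0 < r_1 \le \dots \le r_d \le 1$. Then $I$ preserves $\Omega_r$, and the space $\cS_k(r)$ of \emph{$r$-overconvergent automorphic forms} is the Banach space of $I$-invariant series which converge at $r$. (So smaller $r$ means more overconvergence.) It is the orthogonal sum of the spaces $\cS_k(r)_\m$ of forms with coefficients in $\Pi_\m$. Evaluating at the $\xi_i$ and putting $z_0=1$ gives an isometry
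\begin{equation}\label{free}
\cS_k(r) \cong \mathcal{O}(\Omega_r)^h,
\end{equation}
since $F(z)(\xi_i \gamma) = F(\gamma z)(\xi_i)$ for $\gamma \in I$. In particular, restriction to a smaller admissible polydisc has dense image.

Let $t = \mathrm{diag}(1, p^{-1}, \dots, p^{-1})$, and let $n_j(a)$ be the elementary matrix with $a$ in position $(0,j)$. The Hecke operator attached to $ItI$ is
\[ U = t\, T_1 \cdots T_d, \qquad T_j = \sum_{a=0}^{p-1} n_j(a/p). \]
Note that $v_x(tF) = v_{x+\one}(F)$. The operator $U$ maps $\cS_k(\one)$ continuously into every $\cS_k(r)$, so it is compact on each of these spaces, and its finite slope generalised eigenforms do not depend on $r$.

Put $x_0 = 0$, and call $x \in \mathbb{R}^d_{>0}$ \emph{generic} if no difference $x_i - x_j$ with $0 \le i < j \le d$ is an integer. Then $\Omega_x$ is preserved by the Iwahori subgroup
\[ I_x = \{\gamma \in \GL_n(\Qp) : v(\gamma_{ij}) \ge x_i - x_j,\ v(\det \gamma) = 0\}. \]
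This is conjugate to $I$ by a monomial matrix, and equals $I$ if $x$ is admissible. For $a \in (\mathbb{Z}/(p-1))^n$ let $\chi_a$ be its character $\gamma \mapsto \prod \overline{\gamma_{ii}}^{\,a_i}$, and let $m_\m(a)$ be the dimension of the $\chi_a$-eigenspace of $I$ in $\overline{\Pi}_\m$. The following lemma is the only place where Galois representations are used; it is proved in \S\ref{appendix}.

\begin{lemma}\label{galois}
If $m_\m(a)$ and $m_\m(a')$ are both nonzero, then each $a_i$ is at distance at most $d$ from some $a'_j$ in the cyclic group $\mathbb{Z}/(p-1)$.
\end{lemma}

\begin{corollary}\label{gap}
Let $g$ be a positive integer with $p > 4n(d+g)$. For each $\m$ there is an integer $c$, with $1 \le c \le \frac{p-3}{2}$, having the following property. Let $q$ be a power of $p$ and $N = k + cq$. If $x$ is generic, and $F \ne 0$ is an $I_x$-invariant series with coefficients in $\Pi_\m$ which converges at $x$, then every leading exponent of $F$ at $x$ satisfies $\big| |\mu| - N \big| \ge g$.
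\end{corollary}

\begin{proof}
Fix $a'$ with $m_\m(a') \ne 0$. At most $n(2d+2g-1) < \frac{p-3}{2}$ classes lie at distance less than $d+g$ from some $a'_j$, so we may choose $c$ such that $-c$ is not among them.

As $x$ is generic, the inequalities defining $I_x$ are strict off the diagonal. So for $\gamma \in I_x$, the series $F(\gamma z)$ and $F(\gamma_{00}z_0, \dots, \gamma_{dd}z_d)$ differ by a series of valuation greater than $v_x(F)$. Since $F(\gamma z) = \gamma(F(z))$, a leading coefficient $F_\mu$, scaled to have norm 1, reduces to an eigenvector of $I_x$ with character $\chi_{(k-|\mu|,\mu)}$. Conjugating $I_x$ to $I$ only permutes the entries of this tuple, so by Lemma \ref{galois} the class of $k - |\mu|$ is within $d$ of some $a'_j$. But $k - |\mu| \equiv -c + (N - |\mu|) \bmod (p-1)$, and the result follows.
\end{proof}

\section{Computation of a determinant}
\label{det}

Each $T_j$ involves only two of the variables, so we now study binary forms. For each $\alpha \in \mathbb{P}^1(\Fp)$, choose a $\Zp$-basis $\lambda_\alpha, \lambda'_\alpha$ of the linear forms in two variables such that $\lambda_\alpha \bmod p$ vanishes at $\alpha$. The \emph{expansion at $\beta$} of a homogeneous function is the power series in $y$ obtained by setting $\lambda_\beta = y$ and $\lambda'_\beta = 1$. For $\alpha \ne \beta$ the expansion of $\lambda_\alpha$ is $u_{\alpha\beta}(1 + w_{\alpha\beta}y)$ with $u_{\alpha\beta} \in \Zp^\times$, and as $\alpha$ varies $w_{\alpha\beta}$ runs through the residue classes mod $p$.

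Let $V$ be the module of binary forms of degree $\ell - 1$ over $\Zp$.

\begin{theorem}\label{matrix}
Let $1 \le c \le \frac{p-3}{2}$, let $q$ be a power of $p$ which is sufficiently large in terms of $p$, and let $1 \le \ell \le (c+1)q$. Then the cokernel of
\[ \Theta : \bigoplus_\alpha V \to \bigoplus_\beta \Zp[y]/y^\ell, \qquad (P_\alpha) \mapsto \Big(\text{expansion at $\beta$ of } \sum_{\alpha \ne \beta} \lambda_\alpha^{-cq} P_\alpha\Big) \]
is killed by $p$.
\end{theorem}

\begin{proof}
Both modules are free of rank $(p+1)\ell$. We shall show that $\Theta \bmod p$ has corank at least $(c+1)\ell$, and that $v(\det \Theta) \le (c+1)\ell$. These force every elementary divisor to be 1 or $p$. Throughout, $O(1)$ is bounded in terms of $p$ alone.

\emph{The corank.} Let $f$ be a homogeneous polynomial of degree $c$ on the space of linear forms over $\Fp$, and let $P \in V/pV$. Take $P_\alpha = f(\lambda_\alpha)P$. Modulo $p$, the $\beta$-component of its image is
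\[ P \sum_{w \in \Fp} f(\lambda'_\beta + w\lambda_\beta)(1 + wy^q)^{-c}. \]
Only the powers $y^{iq}$ with $i \le c$ survive mod $y^\ell$. Their coefficients in the summand are polynomials in $w$ of degree at most $2c < p-1$, so the sum vanishes. Since $f$ is determined by the values $f(\lambda_\alpha)$, the corank is at least $(c+1)\ell$.

\emph{Varying the exponent.} Write $u = \omega(u)\langle u \rangle$, where $\omega$ is the Teichm\"uller character. Define $\Theta(s)$ by replacing the expansion of $\lambda_\alpha^{-cq}$ at $\beta$ with
\[ \omega(u_{\alpha\beta})^{-c} \langle u_{\alpha\beta} \rangle^s (1 + w_{\alpha\beta}y)^s. \]
For integers $s \equiv -c \bmod (p-1)$ this is the expansion of $\lambda_\alpha^s$; in particular $\Theta = \Theta(-cq)$. The determinant $D(s)$ of $\Theta(s)$ lies in the Tate algebra $\Qp\langle s \rangle$.

Expansion at $\beta$ is an isomorphism $V \to \Zp[y]/y^\ell$. Hence $D(0)$ is a unit times $(\det A)^\ell$, where $A$ has zero diagonal and $A_{\beta\alpha} = \omega(u_{\alpha\beta})^{-c}$. Define $A'$ likewise with exponent $+c$. For $\beta \ne \beta'$ the ratio $u_{\alpha\beta'}/u_{\alpha\beta}$ runs through $\Fp^\times$ as $\alpha$ runs through the other points, so $A \cdot {}^tA' = p$. As in the previous step, $A' \bmod p$ kills $(f(\lambda_\alpha))_\alpha$ for all $f$ of degree $p-1-c$, so $v(\det A') \ge p-c$. Thus $v(\det A) \le c+1$, and
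\begin{equation}\label{atzero}
v(D(0)) \le (c+1)\ell.
\end{equation}

\emph{The size of $D$.} In the $\alpha$-th copy of $V$ we use the basis
\[ \lambda_\alpha^{\ell-1} Z^{b - p\lfloor b/p \rfloor}(Z^p - Z)^{\lfloor b/p \rfloor} \quad (0 \le b < \ell), \qquad Z = \lambda'_\alpha/\lambda_\alpha. \]
The series $\sum a_i y^i/i!$ with $a_i \in \Zp\langle s \rangle$ form a ring containing $\Zp[[y]]$, $\langle u_{\alpha\beta} \rangle^s$ and $(1 + w_{\alpha\beta}y)^s$. The expansion of $Z^p - Z$ at $\beta \ne \alpha$ lies in the ideal $(p,y)$ of $\Zp[[y]]$, so its $j$-th power is divisible by $j!$ in this ring. Hence the matrix entry in a row $y^i$ and a column $b$ lies in $(\lfloor b/p \rfloor!/i!)\, \Zp\langle s \rangle$. Since $v(b!) = \lfloor b/p \rfloor + v(\lfloor b/p \rfloor!)$, we obtain $D \in p^{-B}\Zp\langle s \rangle$, where
\[ B = (p+1)\sum_{b<\ell} \lfloor b/p \rfloor = \frac{p+1}{2p}\ell^2 - \frac{p+1}{2}\ell + O(1). \]

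\emph{The zeros of $D$.} From now on $\sigma$ runs over the positive integers congruent to $-c \bmod (p-1)$, and $x_+ = \max(x,0)$. We have
\[ \sum_{\alpha \ne \beta} \lambda_\alpha^\sigma P_\alpha = \sum_{\alpha} \lambda_\alpha^\sigma P_\alpha - \lambda_\beta^\sigma P_\beta. \]
The first term on the right is a form of degree $\sigma + \ell - 1$ which does not depend on $\beta$, and the expansion of the second is divisible by $y^\sigma$. So $\Theta(\sigma)$ has rank at most $\sigma + \ell + (p+1)(\ell-\sigma)_+$, and $D$ vanishes at $\sigma$ to order at least
\[ M(\sigma) = \big(\min(p\sigma - \ell,\ p\ell - \sigma)\big)_+. \]
Therefore $D(s) = H(s) \prod_\sigma (s-\sigma)^{M(\sigma)}$ with $H \in p^{-B}\Zp\langle s \rangle$.

Put $e(\sigma) = (p\ell - \sigma)_+ - (\ell - \sigma)_+$, so that $M(\sigma) = e(\sigma) - e(p\sigma)$. The $\sigma$ divisible by $p$ are exactly the numbers $p\sigma$, so $\sum e(\sigma)v(\sigma) = \sum e(p\sigma)(v(\sigma)+1)$. There are $\lfloor \frac{x+c}{p-1} \rfloor$ values $\sigma \le x$, and so
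\begin{align*}
\sum_\sigma M(\sigma)v(\sigma) &= \sum_\sigma e(p\sigma) = p\int_{\ell/p}^{\ell} \Big\lfloor \frac{x+c}{p-1} \Big\rfloor \mathrm{d}x \\
&= \frac{p+1}{2p}\ell^2 + \Big(c - \frac{p-1}{2}\Big)\ell + O(1) = B + (c+1)\ell + O(1).
\end{align*}
By \eqref{atzero}, $v(H(0)) \le -B + O(1)$. On the other hand $v(H(-cq) - H(0)) \ge -B + v(q)$. So $v(H(-cq)) = v(H(0))$ once $q$ is large enough.

It remains to check that $v(\sigma + cq) = v(\sigma)$ whenever $M(\sigma) > 0$, for then $v(D(-cq)) = v(D(0))$ and \eqref{atzero} finishes the proof. This is clear if $q \nmid \sigma$. Otherwise $\sigma = (i(p-1) - c)q$, and $\sigma < p\ell \le p(c+1)q$ forces $1 \le i \le c+1$. Then $i$ and $i+c$ are prime to $p$, and both valuations equal $v(q)$.
\end{proof}

(The zeros $\sigma$ are a local form of the ghost zeros of Bergdall and Pollack \cite{BP}, and the rank argument which produces them is that of \cite[Cor.~3.11]{LTXZ}. The bound on the size of $D$ adapts the halo estimates of \cite{LWX, LTXZ}. Elementary divisors and determinants of a truncated matrix are also studied in \cite[Appendix A]{W}.)

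\begin{corollary}\label{rankone}
With $c, q, \ell$ as above, let $\GL_2(\Zp)$ act isometrically on an $L$-Banach space. Let $\phi = \sum_{i \ge 0} \phi_i X_0^{\ell-1-cq-i}X_1^i$ have coefficients in this space tending to zero, and suppose $\phi$ is invariant under the matrices which are lower triangular mod $p$. Let $\psi_i$ be the coefficients of $\psi = \sum_{a=0}^{p-1} \left(\begin{smallmatrix} 1 & a \\ 0 & 1 \end{smallmatrix}\right)\phi$. Then
\[ \min_{i<\ell} v(\phi_i) \ge \min\Big( \min_{i<\ell} v(\psi_i),\ \min_{i \ge \ell} v(\phi_i) \Big) - 1. \]
\end{corollary}

\begin{proof}
Choose $\gamma_\alpha \in \GL_2(\Zp)$ taking $(0:1)$ to $\alpha$, and let $\lambda_\alpha, \lambda'_\alpha$ be the coordinates of $\gamma_\alpha^{-1}(X_0,X_1)$. The function
\[ \phi^\alpha = \gamma_\alpha \phi = \lambda_\alpha^{-cq} \sum_i (\gamma_\alpha\phi_i)\, \lambda_\alpha^{\ell-1-i}(\lambda'_\alpha)^i \]
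is analytic outside the residue disc of $\alpha$, and by invariance $\gamma\phi^\alpha = \phi^{\gamma\alpha}$ for all $\gamma \in \GL_2(\Zp)$. Now $\psi = \sum_{\alpha \ne (1:0)} \phi^\alpha$. Translating by $\gamma_\beta \iota$, where $\iota$ exchanges the coordinates, we see that the expansion of $\sum_{\alpha \ne \beta} \phi^\alpha$ at $\beta$ is $\sum_i (\gamma_\beta\iota\psi_i)y^i$. So $\Theta$ takes the vector $(\gamma_\alpha\phi_i)_{\alpha,\,i<\ell}$ to $(\gamma_\beta\iota\psi_i)_{\beta,\,i<\ell}$, up to convergent $\Zp$-linear combinations of the $\gamma_\alpha\phi_i$ with $i \ge \ell$. By the theorem, $p\Theta^{-1}$ is integral.
\end{proof}

\section{Spectral expansions}
\label{spectral}

By \cite{Se}, for each integer $N$ there is a $U$-stable decomposition $\cS_k(r)_\m = \cS^{\le N} \oplus \cS^{>N}$. The first summand is the finite-dimensional span of the generalised eigenforms of slope at most $N$, and on the second $(p^{-N}U)^j \to 0$. Let $e_N$ be the projection onto $\cS^{\le N}$; it commutes with restriction to smaller polydiscs. The forms $e_NF$ are the partial sums of the \emph{spectral expansion} of $F$.

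Define the \emph{spacing} of an admissible $r$ by
\[ \delta(r) = \min(r_2 - r_1,\ \dots,\ r_d - r_{d-1},\ 1 + r_1 - r_d) \le 1/d. \]
It is unchanged by adding a multiple of $\one$ to $r$. In this section we assume that
\begin{equation}\label{hyp}
\delta = \delta(r) > 0 \qquad \text{and} \qquad p > 4n(n + 2/\delta).
\end{equation}
Put $g = \lfloor 2/\delta \rfloor + 1$. Then $g\delta > 2$, $g \ge 2d+1$ and $p > 4n(d+g)$. Fix $\m$, take $c$ from Corollary \ref{gap}, and let $N = k + cq$, where $q > |k|$ is a power of $p$ large enough for Theorem \ref{matrix}. All series will have coefficients in $\Pi_\m$.

Let $v_x^-(F)$ and $v_x^+(F)$ be the valuations at $x$ of the parts of $F$ with $|\mu| \le N$ and $|\mu| > N$ respectively. For $F \ne 0$ with $v_x(F) > -\infty$, put
\[ R_x(F) = v_x^+(F) - v_x^-(F) \in [-\infty, +\infty]. \]
This is positive when the lower part dominates. We shall follow it as $x$ moves in the direction $\one$.

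\begin{lemma}\label{drift}
Let $F \ne 0$ with $v_x(F) > -\infty$. Suppose that $x + \tau\one$ is generic for $0 < \tau < \tau'$, and that $F$ is invariant under the Iwahori subgroup common to these points. Then, as functions of $\tau \in [0, \tau']$:
\begin{enumerate}
\item $v^-$ grows at rate at most $N$, and at most $N-g$ where $R \ge 0$;
\item $v^+$ grows at rate at least $N$, and at least $N+g$ where $R \le 0$;
\item $R$ grows at rate at least $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $v^\pm$ is either identically infinite, in which case there is nothing to prove about it or about $R$, or else continuous on $[0,\tau']$ and locally piecewise linear on $(0,\tau']$. Its derivative is $|\mu|$, for an exponent $\mu$ attaining the relevant minimum. For the smaller of $v^-$ and $v^+$, this $\mu$ is a leading exponent of $F$, so Corollary \ref{gap} applies. This gives (1) and (2), and hence (3).
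\end{proof}

Let $r^+ = r + (1 - r_d)\one$, and consider the path $x(\tau) = r^+ + \tau\one$ for $0 \le \tau \le 1$. Its $j$-th coordinate equals 1 at $\tau_j = r_d - r_j$. Putting $\tau_0 = 1$, we have
\[ 0 = \tau_d < \dots < \tau_1 < \tau_0 = 1, \qquad \tau_{j-1} - \tau_j \ge \delta. \]
On $(\tau_j, \tau_{j-1})$ the point $x(\tau)$ is generic, with a constant Iwahori subgroup $I^{(j)}$; we put $I^{(d+1)} = I$, and note that $I^{(1)} = t^{-1}It$. In passing from $I^{(j+1)}$ to $I^{(j)}$, the lower bounds on $v(\gamma_{0j})$ and $v(\gamma_{j0})$ change from $(0,1)$ to $(-1,2)$, and the others are unchanged. So the $n_j(a/p)$ represent $I^{(j)}/(I^{(j)} \cap I^{(j+1)})$.

\begin{lemma}\label{wall}
Let $F \ne 0$ converge at $x = x(\tau_j)$, where $1 \le j \le d$, and be invariant under $I^{(j+1)}$. Then $v_x(T_jF) \ge v_x(F)$, and $T_jF$ is $I^{(j)}$-invariant on $\Omega_{x(\tau)}$ for $\tau_j < \tau \le \tau_{j-1}$. If $R_x(F) > 1$, then
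\[ v_x^-(T_jF) \le v_x^-(F) + 1 \qquad \text{and} \qquad R_x(T_jF) \ge -1. \]
\end{lemma}

\begin{proof}
Since $x_j = 1$, the substitution $z_0 \mapsto z_0 - az_j/p$ does not decrease $v_x$. Invariance follows from the description of the cosets.

Let $\GL_2(\Zp)$ act on $(X_0, X_1) = (z_0, z_j/p)$, fixing the remaining variables $z'$. This embeds it in $\GL_n(\Qp)$, taking $\left(\begin{smallmatrix} 1 & a \\ 0 & 1 \end{smallmatrix}\right)$ to $n_j(a/p)$, and taking the matrices which are lower triangular mod $p$ into $I^{(j+1)}$. Write $F = \sum_\nu (z')^\nu \phi^{(\nu)}(X_0,X_1)$. For $|\nu| \le N$ put $\ell = N + 1 - |\nu|$. Then $1 \le \ell \le (c+1)q$, and $\phi^{(\nu)}$ is homogeneous of degree
\[ k - |\nu| = \ell - 1 - cq. \]
So Corollary \ref{rankone} applies to every such $\phi^{(\nu)}$, with the same $c$ and $q$, and its first $\ell$ coefficients are exactly those belonging to the lower part of $F$. Adding $v_x((z')^\nu)$ and taking the minimum over $\nu$, we get
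\[ v_x^-(F) \ge \min\big(v_x^-(T_jF),\ v_x^+(F)\big) - 1. \]
If $R_x(F) > 1$ this forces the first inequality. The second follows, as $v_x^+(T_jF) \ge v_x(F) = v_x^-(F)$.
\end{proof}

\begin{theorem}\label{cone}
Let $0 \ne F \in \cS_k(r)_\m$.
\begin{enumerate}
\item If $R_{r^+}(F) > 1$, then $v^-_{r^+}(UF) \le v^-_{r^+}(F) + N - 1$. Moreover $R_{r^+}(UF) > 1$ and $R_r(UF) \ge gr_1 - 1$.
\item If $UF \ne 0$ and $R_{r^+}(UF) \le 1$, then $R_{r^+}(F) \le 1$ and $v^+_{r^+}(UF) \ge v^+_{r^+}(F) + N + 1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We move along the path, applying $T_j$ on reaching $\tau_j$, so that on $[\tau_j, \tau_{j-1}]$ we are following $T_j \cdots T_dF$. On the last interval, the valuations $v^\pm$ of this series at $x(\tau)$ are those of $UF$ at $x(\tau) - \one$. This point is $r$ when $\tau = \tau_1 + r_1$, and $r^+$ when $\tau = 1$.

Suppose $R > 1$ on reaching $\tau_j$. By Lemma \ref{wall} we leave with $R \ge -1$, so by Lemma \ref{drift} we reach $\tau_{j-1}$ with $R \ge g\delta - 1 > 1$. On the way $R \ge 0$ except during an initial time at most $1/g$. Including the jump at $\tau_j$, the increase in $v^-$ is therefore at most $(N-g)(\tau_{j-1} - \tau_j) + 2$. The sum of these bounds is $N - g + 2d \le N-1$, and (1) follows.

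In case (2), the same argument shows that $R \le 1$ on reaching every $\tau_j$. Applying $T_j$ then lowers $v^+$ by at most 1, since it does not lower $v$. On each interval $R \le 0$ except during a final time at most $1/g$. So the total increase in $v^+$ is at least $N + g - 2d \ge N+1$.
\end{proof}

\begin{corollary}\label{separate}
If $F_1 \in \cS^{\le N}$ and $F_2 \in \cS^{>N}$ are nonzero, then
\[ R_r(F_1) \ge gr_1 - 1 \qquad \text{and} \qquad R_r(F_2) \le 1 - g(1 - r_d). \]
\end{corollary}

\begin{proof}
If $R_{r^+}(F_2) > 1$, then iterating (1) gives $v_{r^+}(U^jF_2) \le v^-_{r^+}(F_2) + (N-1)j$, contradicting $(p^{-N}U)^jF_2 \to 0$. So $R_{r^+}(F_2) \le 1$, and we apply Lemma \ref{drift} between $r$ and $r^+$.

On the finite-dimensional space $\cS^{\le N}$ the operator $p^NU^{-1}$ has integral eigenvalues, so its powers are bounded. If $R_{r^+}(F_1) \le 1$, then iterating (2) gives $v^+_{r^+}(U^{-j}F_1) \le v^+_{r^+}(F_1) - (N+1)j$, a contradiction. So $R_{r^+} > 1$ for every nonzero element of $\cS^{\le N}$. Now apply (1) to $U^{-1}F_1$.
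\end{proof}

\section{The spectral expansion conjecture}

We can now prove the results announced in \S 1.

\begin{theorem}[Spectral expansion theorem]\label{main}
Let $r$ be admissible, with $\delta(r) > 0$ and $p > 4n(n + 2/\delta(r))$. For each $\m$ there is an integer $c$, with $1 \le c \le \frac{p-3}{2}$, such that for every $k \in \mathbb{Z}$ and every $F \in \cS_k(r)_\m$ we have
\[ \lim_{j \to \infty} e_{k + cp^j}F = F \]
in the supremum norm on $\Omega_r$. For $j$ large, $e_{k+cp^j}$ has norm at most $p$.
\end{theorem}

\begin{proof}
We keep the notation of \S\ref{spectral}. Put $\theta = \max(-1,\ 1 - g(1-r_d))$. Then $|\theta| \le 1$, and $\theta < gr_1 - 1$ because $r_1 > 0$ and $g(1 + r_1 - r_d) > 2$. Consider the valuation $v' = \min(v_r^- + \theta,\ v_r^+)$.

Let $F = F_1 + F_2$ with $F_1 \in \cS^{\le N}$ and $F_2 \in \cS^{>N}$ nonzero. Corollary \ref{separate} gives $v_r^+(F_1) > v'(F_1)$ and $v_r^+(F_2) = v'(F_2)$. If $v'(F_1) = v'(F_2)$, it follows that $v_r^+(F) = v'(F_2)$. So in all cases $v'(F) = \min(v'(F_1), v'(F_2))$. As $v' - v_r$ takes values in an interval of length at most 1, both $e_N$ and $1 - e_N$ have norm at most $p$.

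The same holds at $r' = r - \eta\one$ for $0 < \eta < r_1$, with the same $N$. Let $F \in \cS_k(r')_\m$ and $F_2 = F - e_NF$. Either $F_2 = 0$ or $R_r(F_2) \le 1$, so
\[ v_r(F_2) \ge v_r^+(F_2) - 1 \ge v_{r'}(F_2) + N\eta - 1 \ge v_{r'}(F) + N\eta - 2, \]
which tends to infinity with $N$. Such $F$ are dense in $\cS_k(r)_\m$ by \eqref{free}, and the $e_N$ are uniformly bounded, so convergence holds for all $F$.
\end{proof}

When $n = 2$ the spacing is always 1, so for $p > 32$ the theorem covers every admissible radius. For general $n$, the point
\[ r^* = \Big(\frac{1}{2d}, \frac{3}{2d}, \dots, \frac{2d-1}{2d}\Big) \]
has spacing $1/d$, and satisfies \eqref{hyp} as soon as $p > 12n^2$. This one polydisc is enough to give density on all the others.

\begin{corollary}\label{density}
Let $p > 12n^2$. For every $k \in \mathbb{Z}$ and every admissible $r$, the finite slope generalised eigenforms of $U$ span a dense subspace of $\cS_k(r)$.
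\end{corollary}

\begin{proof}
By the theorem they span a dense subspace of $\cS_k(r^*)$, and hence of $\cS_k(\one)$. So it suffices to show that $U : \cS_k(\one) \to \cS_k(r)$ has dense image.

Use \eqref{free} to regard this map as an operator $U_k : \mathcal{O}(\Omega_\one)^h \to \mathcal{O}(\Omega_r)^h$. It is a sum of substitutions, and depends on $k$ only through factors $\lambda^k$, where $\lambda = b_0 + \sum b_iz_i$ with $b_0 \in \Zp^\times$ and $b_i \in \Zp$. Since all $r_i > 0$, we have $U_{k'} \to U_k$ in norm along the sequence $k' = k + (p-1)p^j$. It is thus enough to show that a given tuple of polynomials $f$ has preimages under the $U_{k'}$ which remain bounded as $k' \to \infty$.

For $k' \ge \deg f$, the form $F$ of weight $k'$ corresponding to $f$ is a homogeneous polynomial with coefficients in $\Pi$, and all of $\GL_n(\Qp)$ acts on such polynomials. The polynomial $t^{-1}F$ is $I^{(1)}$-invariant, and $v_\one(t^{-1}F) = v_0(F) = v_0(f)$ because $I$ preserves the Gauss norm. On polynomials, $T_j$ is a bijection from $I^{(j+1)}$-invariants to $I^{(j)}$-invariants. Indeed, in terms of translates under the copy of $\GL_2(\Zp)$ used in Lemma \ref{wall}, it is given by $\psi^\beta = \sum_{\alpha \ne \beta}\phi^\alpha$, with inverse
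\[ \phi^\alpha = p^{-1}\sum_\beta \psi^\beta - \psi^\alpha. \]
This group preserves $v_\one$ on polynomials. So $F$ has a preimage of valuation at least $v_0(f) - d$ at $\one$, as required.
\end{proof}

\begin{corollary}\label{count}
Let $p > 12n^2$ and $k \in \mathbb{Z}$, and let $c$ be attached to $\m$ and $r^*$ as above. For $j$ large and $N = k + cp^j$, the number of slopes at most $N$ on $\cS_k(r)_\m$, counted with multiplicity, is
\[ \sum_{|\mu| \le N} m_\m(k - |\mu|, \mu_1, \dots, \mu_d). \]
Consequently the number of slopes at most $s$ on $\cS_k(r)$ lies between two positive constant multiples of $s^{n-1}$ for all large $s$.
\end{corollary}

\begin{proof}
We may take $r = r^*$ and enlarge $L$ so that the $r_i$ lie in $v(L^\times)$. By the proof of Corollary \ref{gap}, taking leading terms embeds $\overline{\cS_k(r)}$ in the direct sum over $\mu$ of the $\chi_{(k-|\mu|,\mu)}$-eigenspaces of $\overline{\Pi}$. Evaluation at the $\xi_i$ identifies both sides with $\bigoplus_\mu \mathbb{F}^h$, so this map is bijective, and it remains so on $\m$-parts.

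At $r^*$, Corollary \ref{separate} says that $R_r > 0$ on $\cS^{\le N}$ and $R_r < 0$ on $\cS^{>N}$. So these spaces are orthogonal, and their reductions lie in the sums over $|\mu| \le N$ and $|\mu| > N$ respectively. As the two reductions together span everything, both inclusions are equalities, which gives the formula. The last assertion follows because $m_\m$ is periodic, $\sum_\m m_\m(a) = h$ for all $a$, and successive values of $N$ have bounded ratio.
\end{proof}

These results concern generalised eigenforms; we do not prove that $U$ is semisimple, or that the expansion converges without grouping. The method also leaves open the small primes and the other parabolic subgroups. What is special to projective space is that the exponent $cq$ in the proof of Lemma \ref{wall} is the same for all $\nu$.

\section{Appendix: Tame characters and residual representations}
\label{appendix}

Here we prove Lemma \ref{galois}. It is a coarse form of weight elimination, in the spirit of \cite{EGH}, and needs no hypothesis on the residual representation.

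Suppose $m_\m(a) \ne 0$. As $I$ acts freely on $Y$, a $\chi_a$-eigenvector in $\overline{\Pi}_\m$ lifts to an eigenvector for the Teichm\"uller lift of $\chi_a$. So there is an automorphic representation $\pi$ of $G$, trivial at infinity and with Hecke eigenvalues lifting $\m$, such that $\pi_\mathfrak{p}$ contains this character of $I$. By \cite{Ro}, $\pi_\mathfrak{p}$ is a subquotient of a principal series whose inducing characters restrict to $\omega^{a_0}, \dots, \omega^{a_d}$ on $\Zp^\times$.

By \cite[Theorem 7.2.1]{EGH}, $\pi$ has an associated $n$-dimensional Galois representation of $E$, compatible with the local Langlands correspondence up to semisimplification at split places, including those above $p$. Its semisimplified reduction depends only on $\m$. Its restriction $\rho$ to our decomposition group $\mathrm{Gal}(\overline{\mathbb{Q}}_p/\Qp)$ is potentially semistable, with Hodge--Tate weights $0, \dots, d$ and inertial type $\bigoplus \omega^{a_i}$. (Other conventions change all the signs at once, which does not affect the lemma.) In particular $\rho$ becomes semistable over $\Qp(\varpi_0)$, where $\varpi_0^{p-1} = -p$.

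Choose $\varpi_i$ with $\varpi_{i+1}^p = \varpi_i$, and enlarge $L$ as necessary. Representations over $\mathbb{F}$ of the absolute Galois group of $\bigcup_i \Qp(\varpi_i^{p-1})$ are equivalent to \'etale $\varphi$-modules over $\mathbb{F}((u))$ with a commuting semilinear action of $\Delta = \Fp^\times$, where $\varphi(u) = u^p$ and $\zeta \in \Delta$ sends $u$ to $\zeta u$. We apply Kisin's construction \cite{Ki} to a lattice in $\rho$, keeping track of descent data as in \cite[\S 5]{CL}, and reduce. This shows that the module attached to $\overline{\rho}$ contains a $\Delta$-stable $\mathbb{F}[[u]]$-lattice $\fM$ such that $\Delta$ acts on $\fM/u\fM$ by the characters $\zeta^{a_i}$, and
\[ u^{(p-1)d}\,\fM \subset \varphi^*\fM \subset \fM. \]
Here $\varphi^*\fM$ is the $\mathbb{F}[[u]]$-span of $\varphi(\fM)$. Both properties survive on passing to the graded module for a Jordan--H\"older filtration of $\overline{\rho}$, since $\Delta$ has order prime to $p$ and the matrix of $\varphi$ is block triangular in a suitable basis of $\fM$. Hence $a$ and $a'$ give two such lattices $\fM$ and $\fM'$ in the same module.

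Let $s \in \mathbb{Z}$ be minimal with $u^s\fM \subset \fM'$. Then $ps$ is minimal with $u^{ps}\varphi^*\fM \subset \varphi^*\fM'$. But
\[ u^{s+(p-1)d}\varphi^*\fM \subset u^{(p-1)d}\,\fM' \subset \varphi^*\fM', \]
so $ps \le s + (p-1)d$, that is, $s \le d$. By symmetry, $u^d\fM \subset \fM' \subset u^{-d}\fM$.

Finally, take a vector $e \in \fM \setminus u\fM$ on which $\Delta$ acts by $\zeta^{a_i}$. There is an integer $b$ with $|b| \le d$ and $u^be \in \fM' \setminus u\fM'$. So $a_i + b$ is one of the $a'_j$, which proves the lemma. \qed

\end{document}
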